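\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\LL}{\mathfrak L}
\newcommand{\N}{\mathcal N}
\newcommand{\Fp}{\mathbb F_p}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\title{On groups with the graded Lie algebra of a parahoric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The graded Lie algebra of the Moy--Prasad filtration of a tame simple group over a local field is the positive part of a loop algebra $L$. We determine the pro-$p$ groups having a filtration with this graded Lie algebra, when $p\geq7$ and the Killing form is nondegenerate. Such a group is either $p$-adic analytic or a group of semilinear automorphisms of the completion of $L$. It is commensurable with a parahoric unless it acts faithfully on the field of scalars. This last case occurs for every root system: in characteristic $p$, the pro-$p$ radical of a parahoric shares its graded Lie algebra and its whole lattice of closed normal subgroups with continuum many pairwise non-commensurable groups, none of which is linear over a local field. These groups are hereditarily just infinite and of finite width.

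\medskip\noindent
{\em Keywords:} parahoric subgroups, loop algebras, pro-$p$ groups of finite width, Nottingham group. {\em MSC:} 20G25, 20E18, 20F40.
\end{abstract}

\section{Introduction}

Let $F$ be a nonarchimedean local field whose residue field $k$ has characteristic $p$. Let $G$ be an absolutely simple adjoint group over $F$, let $x$ be a point of its building, and let $(G_{x,r})_{r\geq0}$ be the filtration of the parahoric subgroup at $x$ defined in \cite{pr} and \cite{mp}. Court\`es \cite{c1} used these filtrations to describe the open normal pro-nilpotent subgroups of a parahoric. This paper is about the converse problem: to what extent do the commutator relations between the successive quotients, or the normal subgroups, determine the group?

The commutator relations are encoded by a loop algebra. Let $\g$ be the Lie algebra of an absolutely simple group over $k$, graded by $\mathbb Z/m\mathbb Z$. Set
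\[L=\bigoplus_{n\in\mathbb Z}L_n,\qquad L_n=\g_{n\bmod m}\,\tau^n\subset\g\otimes k[\tau^{\pm1}].\]
This is a Lie algebra over $R=k[u^{\pm1}]$, where $u=\tau^m$. Suppose for example that $G$ is split and that $m\alpha(x)\in\mathbb Z$ for every root $\alpha$, and put the root space of $\alpha$ in degree $m\alpha(x)$. Then $\bigoplus_{n\geq1}G_{x,n/m}/G_{x,(n+1)/m}$ is $L_{\geq1}$, whatever the field $F$. Tame nonsplit groups lead to loop algebras in the same way (see \cite{pr}, \cite{ry}). We allow any grading, and we assume throughout:

\medskip
{\em (H): $p\geq7$, and the Killing form of $\g$ is nondegenerate.}
\medskip

\noindent The second condition holds when $p$ exceeds the Coxeter number.

A {\em group of type $L$} is a pro-$p$ group $\Gamma$ with a chain of open normal subgroups $\Gamma=\Gamma_{n_0}\supset\Gamma_{n_0+1}\supset\cdots$, where $n_0\geq1$, such that $\bigcap\Gamma_n=1$ and $[\Gamma_a,\Gamma_b]\subset\Gamma_{a+b}$, together with an isomorphism of graded Lie rings
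\[\gr\Gamma=\bigoplus_{n\geq n_0}\Gamma_n/\Gamma_{n+1}\simeq L_{\geq n_0}.\]
We write $\bar\gamma\in L_n$ for the class of $\gamma\in\Gamma_n$. Nothing is assumed about $p$-th powers, and no torus, root subgroup or linear representation is given.

Let $E=k((u))$ and $\LL=L\otimes_RE$, with the valuation $v$ given by the degree in $\tau$. Let $\Aut(\LL)$ be the group of semilinear automorphisms of the Lie $E$-algebra $\LL$, and let $\varphi:\Aut(\LL)\to\Aut(E)$ be the natural map. For $n\geq1$, let $A_n$ be the group of all $g\in\Aut(\LL)$ such that $g-1$ raises valuations by at least $n$. Set $P_n=A_n\cap\ker\varphi$ and $P=P_1$. In the split example with $F=E$, we have $P_n=G_{x,n/m}$.

We first recover the field $E$ and the Lie algebra $\LL$ from the group.

\begin{propo}\label{lin}
Let $\Gamma$ be a group of type $L$ which is not $p$-adic analytic. There is a continuous injective homomorphism $\rho:\Gamma\to A_1$ such that, for every $n\geq n_0$ and $\gamma\in\Gamma_n$,
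\[\rho(\gamma)=1+\ad\bar\gamma+(\text{terms of degree}>n).\]
\end{propo}

Let $\N$ be the Nottingham group, which consists of the $k$-automorphisms $\sigma$ of $E$ with $\sigma(u)\equiv u\bmod u^2$. The proposition leads to our main result.

\begin{theo}\label{main}
A group $\Gamma$ of type $L$ is of exactly one of the following kinds.
\begin{enumerate}
\item[(i)] $\Gamma$ is $p$-adic analytic. It is then commensurable with a parahoric subgroup of an absolutely simple group over a finite extension of $\mathbb Q_p$.
\item[(ii)] $\Gamma$ is not $p$-adic analytic, and $\rho(\Gamma_n)=P_n$ for all large $n$.
\item[(iii)] $\Gamma$ is not $p$-adic analytic, and $\varphi\rho$ embeds it in $\N$. Then no open subgroup of $\Gamma$ is linear over a local field, and every closed abelian subgroup of $\Gamma$ has Hausdorff dimension $0$.
\end{enumerate}
\end{theo}

One might expect the third kind to be empty in higher rank, or at least to be detected by its normal subgroups. Neither is true.

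\begin{theo}\label{ex}
Assume $p\nmid m$, and let $c\geq1$. There are $2^{\aleph_0}$ pairwise non-commensurable groups $\Gamma=\Gamma_1$ of type $L$ and of the third kind, each with a homeomorphism $\Gamma\to P$ which:
\begin{itemize}
\item maps $\Gamma_n$ onto $P_n$ and induces a group isomorphism $\Gamma_n/\Gamma_{n+c}\simeq P_n/P_{n+c}$, for every $n$;
\item induces a bijection between the closed normal subgroups of $\Gamma$ and those of $P$, and matches the lower central series.
\end{itemize}
In particular, there are $2^{\aleph_0}$ commensurability classes of hereditarily just infinite pro-$p$ groups of finite width.
\end{theo}

Court\`es \cite{c2} has characterized congruence quotients of parahorics within an axiomatic class of algebraic groups; the reductive quotient is part of his data. For pro-$p$ groups, passing from a loop algebra back to the group is a step in the programme of classifying just infinite groups of finite width by Lie methods (see \cite{ls}, \cite{klp}, \cite{sh}). Apart from linear groups, the hereditarily just infinite examples known to us are the Nottingham group and certain of its subgroups \cite{fe}, \cite{bk}, \cite{er}, and they form countably many commensurability classes. The closest precedent is due to Ershov \cite{er}, whose groups are nonlinear deformations of a congruence subgroup of $SL_2(\Fp[[t]])$, built from fractional linear transformations. We do not treat the primes excluded by (H).

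The idea behind Proposition \ref{lin} is that the commutator map of $\Gamma$ is a formal deformation of $L$, each term of which is defined only in large degrees. We show that such deformations are trivial. Theorem \ref{ex} is proved by deforming $P$ inside $P\rtimes\N$. The last section applies the results to locally compact groups. It shows that one nontrivial semisimple element of the reductive quotient, or an open embedding in a simple group, rules out the third kind.

\section{Generalities}

\subsection{Notation}

We write $[g,h]=ghg^{-1}h^{-1}$. Subgroups of profinite groups are closed, and homomorphisms between them are continuous, as are linear representations. Two groups are commensurable if they have isomorphic open subgroups. The {\em depth} of an element $\gamma$ of a group of type $L$ is the supremum of the $n$ such that $\gamma\in\Gamma_n$.

Set $S=\Fp[u^{\pm1}]$. Linear maps are $\Fp$-linear unless another ring is named. We have $v(u)=m$, and every automorphism of $E$ preserves $v$. For $n\geq1$, let $\N_n$ be the group of all $\sigma\in\Aut(E)$ such that $\sigma-1$ raises $v$ by at least $n$. Then $\N=\N_1$ is an open pro-$p$ subgroup of the profinite group $\Aut(E)$, and
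\[[A_a,A_b]\subset A_{a+b},\qquad[\N_a,\N_b]\subset\N_{a+b},\qquad\varphi(A_n)\subset\N_n.\]

\subsection{Loop algebras}

By (H), $\g$ is an absolutely simple Lie algebra, and the Killing forms of $L$ over $R$ and over $S$ are perfect pairings. Let $\kappa$ be the second one, and let $(x_i)$, $(x^i)$ be homogeneous dual bases of $L$ over $S$. The tensor $\sum x^i\otimes x_i\in L\otimes_SL$ is invariant, and
\begin{equation}\label{cas}
\sum_i\ad(x^i)\ad(x_i)=1.
\end{equation}
Indeed, by invariance of $\kappa$, the sum $\sum\kappa([x^i,[x_i,y]],z)$ is the trace of $\ad y\ad z$, that is $\kappa(y,z)$. The same holds over $R$. The usual Casimir argument now gives
\begin{equation}\label{wh}
H^j_S(L,L)=H^j_R(L,L)=0\qquad(j=1,2),
\end{equation}
where the index is the ring over which the cochains are multilinear.

It follows that $P_n/P_{n+1}\simeq L_n$, so that $P$ is of type $L$. Indeed, the leading term of $g-1$, for $g\in P_n$, is an $R$-linear derivation, hence inner. Conversely, for $y\in L_n$, the map $1+\ad y$ preserves the bracket up to terms of degree $>n$, and (\ref{wh}) allows us to remove these one at a time.

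\begin{lemme}\label{id}
For every $N$ there is a constant $C\geq0$ with the following property. If $M\subset L$ is a graded additive subgroup with $[L_{\geq N},M]\subset M$ and $M_n\neq0$, then $[L_{\geq N},M]\supset L_{\geq n+C}$.
\end{lemme}

Multiplying by a power of $u$ and shrinking $M$, we may assume that $0\leq n<m$ and that $M$ is generated as an $L_{\geq N}$-module by one element of $L_n$. This leaves finitely many cases. In each of them $M'=[L_{\geq N},M]$ is a nonzero graded $k[u]$-module, and $RM'$ is a graded ideal of $L$. Since $\g$ is simple, $RM'=L$. Hence $M'$ contains $L_j$ for all large $j$. $\Box$

In particular, for $N\geq1$, $[L_{\geq N},L_{\geq N}]$ has finite index in $L_{\geq N}$, so the Lie ring $L_{\geq N}$ is finitely generated.

\subsection{Normal subgroups}

\begin{propo}\label{sand}
Let $\Gamma$ be of type $L$, let $N\geq n_0$, and let $C$ be as in Lemma \ref{id}. If a subgroup $H$ of $\Gamma$ is normalized by $\Gamma_N$ and has an element of depth $n$, then $H\supset\overline{[\Gamma_N,H]}\supset\Gamma_{n+C}$.
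\end{propo}

Apply Lemma \ref{id} to $\gr H$, and use successive approximation. $\Box$

Thus every nontrivial normal subgroup of an open subgroup of $\Gamma$ is open, that is, $\Gamma$ is hereditarily just infinite. The lower central quotients of $\Gamma$ have bounded order, that is, $\Gamma$ has finite width. No open subgroup of $\Gamma$ is soluble.

\begin{coro}\label{shift}
An isomorphism $f$ between open subgroups of two groups $\Gamma,\Gamma'$ of type $L$ changes depths by a bounded amount.
\end{coro}

For large $n$, the group $f(\Gamma_n)$ is normalized by a fixed $\Gamma'_N$, so it lies between $\Gamma'_{n'+C}$ and $\Gamma'_{n'}$ for some $n'$. Both $\log|\Gamma:\Gamma_n|$ and $\log|\Gamma':\Gamma'_n|$ are equal to $\frac nm\log|\g|+O(1)$. Hence $n'-n$ is bounded. $\Box$

\subsection{Germs}

An $r$-linear {\em germ} of degree $d$ is an $r$-linear map $(L_{\geq N})^r\to L$, homogeneous of degree $d$, defined for some $N$. Two such maps are identified if they agree after increasing $N$. Germs can be composed.

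Let $Y$ be the graded ring of finite sums of linear germs. It contains $R$ and $\ad L$, and $L$ acts on it by $x\cdot\lambda=\ad(x)\lambda-\lambda\ad(x)$. Set
\[\delta\lambda=u\lambda-\lambda u.\]
The operator $\delta$ commutes with the action of $L$. A germ commuting with a power $u^j$, $j\geq1$, extends uniquely to an endomorphism of $L$ commuting with $u^j$.

\begin{lemme}\label{germ}
The operator $\delta:Y\to Y$ is surjective. An element of $Y$ which commutes with $\ad L_{\geq N}$ for some $N$ belongs to $R$.
\end{lemme}

Given $\lambda$ defined on $L_{\geq N}$, set $\lambda'=0$ on $L_n$ for $N\leq n<N+m$, and define $\lambda'(uy)=u\lambda'(y)-\lambda(y)$ recursively. Then $\delta\lambda'=\lambda$.

By (\ref{cas}), for large $j$ every element of $ku^j$ is a sum of products $\ad(x)\ad(x')$ with $x,x'\in L_{\geq N}$. An element commuting with $\ad L_{\geq N}$ therefore commutes with $R$. It extends to an $R$-linear endomorphism of $L$ commuting with $\ad L$, which is a scalar because $\g$ is absolutely simple. $\Box$

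\section{Cocycles in large degrees}

For a linear germ $\lambda$, set $d\lambda(x,y)=[\lambda x,y]+[x,\lambda y]-\lambda[x,y]$. An alternating bilinear germ is a {\em cocycle} if it satisfies the $2$-cocycle identity for the adjoint representation whenever its three arguments have large degree. The aim of this section is the following result.

\begin{propo}\label{rig}
Every cocycle $\nu$ of positive degree is equal to $d\lambda$ for some linear germ $\lambda$ of the same degree.
\end{propo}

For cochains defined everywhere, rigidity of current algebras is classical in characteristic zero; see \cite{lr}. Here we must first make the germs periodic, so that they extend to $L$.

\begin{lemme}\label{tors}
Let $\n=L_{\geq N}$ with $N\geq1$, and let $\mu:\n\to Y$ be a homogeneous $1$-cocycle. There is a homogeneous $\lambda\in Y$ such that $\delta^3\mu(x)=x\cdot\lambda$ for all $x\in\n$.
\end{lemme}

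Let $u_0$ and $u_1$ be left and right multiplication by $u$ on $Y$. Then $Y$ is a module over $B=\Fp[u_0^{\pm1},u_1^{\pm1}]$, and $\delta=u_0-u_1$. Extend the action of $\n$ and the cocycle $\mu$ to $\n\otimes B$ by $B$-linearity. Let $\tilde u$ be multiplication by $u$ on the factor $\n$, and set $a=\tilde u-u_1$, $b=\tilde u-u_0$. For $x\in\n$ and $\lambda\in Y$ we have
\[(ax)\cdot\lambda=\ad(x)\,\delta\lambda,\qquad(bx)\cdot\lambda=(\delta\lambda)\ad(x),\]
and the ideal $ab(\n\otimes B)$ acts trivially. So $\mu$ is equivariant on this ideal and vanishes on its derived algebra. For $x,x',y\in\n$ we get
\[\ad(x)\,\delta^2\mu(aby)\,\ad(x')=\mu([ax,[bx',aby]])=\mu([abx,ab[x',y]])=0.\]
By (\ref{cas}), this forces $\delta^2\mu(aby)=0$.

Set $\psi(y)=\delta^2\mu(ay)$. We have just shown that $\psi(uy)=u\psi(y)$, so $\psi$ extends to a left $S$-linear map $L\to Y$. The cocycle identity for the pair $(x,ay)$ gives
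\[\ad(y)\,\delta^3\mu(x)=x\cdot\psi(y)-\psi([x,y])\]
for $x,y\in\n$, and hence for $x\in\n$ and $y\in L$. Take $y=x_i$, multiply on the left by $\ad(x^i)$, and sum over $i$. By (\ref{cas}) and the invariance of $\sum x^i\otimes x_i$, we obtain $\delta^3\mu(x)=x\cdot\sum\ad(x^i)\psi(x_i)$. $\Box$

Next comes a finite-dimensional computation. It uses the action of the Cartan currents on a highest weight space, as in the theory of Weyl modules \cite{cp}.

\begin{lemme}\label{fd}
Let $\Omega$ be an algebraically closed field of characteristic $p$, and set $\s=\g\otimes_{\Fp}\Omega$. Let $A$ be a finite-dimensional $\Omega$-algebra generated by one element $u$, and set $M=\s\otimes_\Omega A$. Let $\mu:M\to\End_\Omega(M)$ be an $\Omega$-linear $1$-cocycle such that
\begin{equation}\label{anti}
(x,y)\mapsto u\,\mu(x)y-\mu(ux)y\quad\text{is antisymmetric.}
\end{equation}
Then $\mu$ is a coboundary.
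\end{lemme}

For the coboundary of $\lambda$, the expression in (\ref{anti}) is $(\lambda u-u\lambda)[x,y]$. So we may modify $\mu$ by coboundaries without losing (\ref{anti}).

The algebra $\s$ is a direct sum of simple Chevalley algebras. Let $\mathfrak h$ be its Cartan subalgebra and $\Phi$ its root system. Decompose $\mu=\sum\mu_\chi$ according to the grading by the root lattice. Each $\chi$ is a sum of three elements of $\Phi\cup\{0\}$. If $\chi\neq0$, there is a root $\alpha$, long in its component, with $\langle\chi,\alpha^\vee\rangle\neq0$, and $|\langle\chi,\alpha^\vee\rangle|\leq6<p$. Since $\mathfrak h$ acts trivially on cohomology, $\mu_\chi$ is a coboundary. We may thus assume that $\mu$ has weight $0$.

Let $0\to M'\to X\to M\to0$ be the extension of $M$-modules defined by $\mu$, where $M'$ is a copy of $M$. It is graded, with weights in $\Phi\cup\{0\}$. Let $\theta$ be the highest root of a component of $\Phi$. Then $X_\theta$ is killed by the positive root spaces of $M$. Let $\alpha$ be a simple root, with $\mathfrak{sl}_2$-triple $(e,h,f)$, and set $r=\langle\theta,\alpha^\vee\rangle\in\{0,1,2\}$. Write $e(a)$, $h(a)$, $f(a)$ for the actions of $e\otimes a$, $h\otimes a$, $f\otimes a$ on $X$.

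If $r=0$, then $f(1)$ kills $X_\theta$, and so does $h(a)=[e(a),f(1)]$. Suppose $r>0$, and let $z\in X_\theta$. From $f(1)^{r+1}z=0$ we get $\prod_{j=0}^r(h(1)-j)z=0$. Since $h(1)-r$ is nilpotent on $X_\theta$, it is zero there. The vector
\[w=rf(a)z-f(1)h(a)z\]
lies in $M'$ and is killed by $e(1)$. On $M'$ we have $e(b)=b\,e(1)$, so $e(b)w=0$ for all $b\in A$. This means $rh(ab)z=h(b)h(a)z$. Hence $a\mapsto h(a)/r$ makes $X_\theta$ an $A$-module, which is an extension of $A$ by $A$. Fix one $\alpha$ with $r>0$, and choose a submodule $V_\theta$ complementary to $M'_\theta$.

Unless the component has type $A_l$ with $l\geq2$, only one simple root has $r>0$, and $V_\theta$ is stable under $\mathfrak h\otimes A$. In type $A_l$ there is a second one, with coroot $h'$, and $r=1$ for both. The difference $h(a)-h'(a)$ factors through an $A$-linear map $M_\theta\to M'_\theta$, which is multiplication by some $\partial(a)\in A$. Since $h$ and $h'$ are multiplicative, $\partial$ is an $\Omega$-derivation of $A$. If $\partial=0$, then $V_\theta$ is again stable.

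For $x,y\in\mathfrak{sl}_{l+1}$, let $x*y$ be the traceless part of $\frac12(xy+yx)$. The formula
\[\mu_\partial(x\otimes a)(y\otimes b)=(x*y)\otimes\partial(a)b\]
defines a cocycle of weight $0$, which we extend by zero to the other components. Since $(h-h')*e_\theta=e_\theta$, the derivation attached to $\mu_\partial$ is $\partial$. Let $\mu'$ be obtained from $\mu$ by subtracting $\mu_\partial$ for each component of type $A_l$, $l\geq2$.

In the extension defined by $\mu'$, every $V_\theta$ is stable under $\mathfrak h\otimes A$. The submodule generated by the $V_\theta$ maps onto $M$. By the Poincar\'e--Birkhoff--Witt theorem, its weight space of weight $\theta$ is $V_\theta$. Every nonzero submodule of $M'$ meets some $M'_\theta$ nontrivially, so the submodule we have built is a complement to $M'$. Therefore $\mu'$ is a coboundary.

It follows that each $\mu_\partial$ satisfies (\ref{anti}). But for $\mu_\partial$ the expression in (\ref{anti}) is $-(x*y)\otimes ab\,\partial(u)$, which is symmetric. Hence $\partial(u)=0$, so $\partial=0$ and $\mu=\mu'$. $\Box$

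\medskip
We can now prove Proposition \ref{rig}. Let $\n=L_{\geq N}$ with $N$ large. For $x\in\n$, let $\nu_x\in Y$ be the germ of $\nu(x,\cdot)$. The cocycle identity gives
\[x\cdot\nu_{x'}-x'\cdot\nu_x-\nu_{[x,x']}=\ad\nu(x,x').\]
Since $\delta$ kills $\ad L$, the map $\mu(x)=\delta\nu_x$ is a $1$-cocycle $\n\to Y$. Replacing $\nu$ by $\nu-d\lambda'$ replaces $\mu(x)$ by $\mu(x)-x\cdot\delta\lambda'$. By Lemma \ref{tors} and the surjectivity of $\delta$, we may therefore assume that $\delta^3\mu=0$, after increasing $N$.

Then $\delta^p\mu=0$. So each $\mu(x)$ commutes with $u^p$ and extends to an endomorphism of $L$. In the notation of Lemma \ref{tors}, $b^p(\n\otimes B)$ acts trivially on $\ker\delta^p$. Hence $\mu$ vanishes on $b^{2p}([\n,\n]\otimes B)$. As $b^{p^2}=\tilde u^{p^2}-u_0^{p^2}$, this gives
\[\mu(u^{p^2}x)=u^{p^2}\mu(x)\qquad(x\in[\n,\n]).\]
Increase $N$ again, and set $S'=\Fp[u^{\pm p^2}]$. Then $\mu$ extends to an $S'$-linear cocycle $L\to\End_{S'}(L)$.

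We claim that there is an $N'$ such that
\begin{equation}\label{unif}
\mu(x)y=u\nu(x,y)-\nu(x,uy)\qquad(x\in\n,\ y\in L_{\geq N'}).
\end{equation}
For each fixed $x$ this holds for large $y$. Choose $N'\geq N$ which works for a finite set of generators of $\n$. Both sides are cocycles $\n\to\operatorname{Hom}(L_{\geq N'},L)$, so they agree on $\n$, as claimed.

For $x$ and $y$ of large degree, (\ref{unif}) gives
\[u\mu(x)y-\mu(ux)y=u^2\nu(x,y)-u\nu(x,uy)-u\nu(ux,y)+\nu(ux,uy).\]
The right side is antisymmetric. By $S'$-bilinearity, (\ref{anti}) holds on all of $L$.

Let $\Omega$ be an algebraic closure of the fraction field of $S'$. The ring $A=S\otimes_{S'}\Omega$ is local, finite-dimensional and generated by $u$. The Lie algebra $L\otimes_{S'}\Omega$ is free over $A$, with special fibre $\s$. The Killing form of $\s$ is nondegenerate, so $H^2(\s,\s)=0$ and $L\otimes_{S'}\Omega\simeq\s\otimes A$. By Lemma \ref{fd}, the class of $\mu$ in $H^1_{S'}(L,\End_{S'}L)$ vanishes after tensoring with $\Omega$. This cohomology group is a graded $S'$-module, hence free. So the class itself vanishes.

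Write $\mu(x)=x\cdot\lambda$ with $\lambda$ homogeneous, and $\lambda=\delta\lambda'$. By (\ref{unif}), the germ $\nu-d\lambda'$ commutes with $u$ in its second argument. Being alternating, it does so in both. It thus extends to an $S$-bilinear cocycle on $L$, which is a coboundary by (\ref{wh}). $\Box$

\section{Proof of Proposition \ref{lin}}

Let $\Gamma$ be of type $L$ and let $c\geq1$. For $a,b\geq\max(c,n_0)$, the group $\Gamma_a/\Gamma_{a+c}$ is abelian, and the commutator induces a biadditive map
\begin{equation}\label{win}
\Gamma_a/\Gamma_{a+c}\times\Gamma_b/\Gamma_{b+c}\to\Gamma_{a+b}/\Gamma_{a+b+c}.
\end{equation}
These maps are antisymmetric, and by the Hall--Witt identity they satisfy the Jacobi identity.

\begin{lemme}\label{exp}
If $\Gamma$ is not $p$-adic analytic, then for every $c$ the group $\Gamma_n/\Gamma_{n+c}$ is killed by $p$ for all large $n$.
\end{lemme}

Let $c=e+1$ be the least integer for which this fails; then $e\geq1$. The $p$-th power map induces a nonzero linear germ $\pi$ of degree $e$. By biadditivity of (\ref{win}), $\pi[x,y]=[x,\pi y]$ in large degrees. By Lemma \ref{germ}, $\pi$ is a nonzero homogeneous element of $R$, so it is bijective. Hence $\overline{\Gamma_n^p}=\Gamma_{n+e}\supset[\Gamma_n,\Gamma_n]$ for large $n$. So $\Gamma_n$ is finitely generated and powerful, and $\Gamma$ is $p$-adic analytic by \cite[Theorem 8.1]{ddms}. $\Box$

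Assume from now on that $\Gamma$ is not $p$-adic analytic. Choose a basis of each $L_n$, $n\geq n_0$, and lift it to $\Gamma_n$. For each $c$ and all large $n$, these lifts identify $\Gamma_n/\Gamma_{n+c}$ with $L_n\oplus\dots\oplus L_{n+c-1}$. The identifications are compatible with the inclusions and projections between such quotients.

The components $L_a\times L_b\to L_{a+b+i}$ of (\ref{win}) therefore define alternating germs $\beta_i$ of degree $i$, and $\beta_0$ is the bracket of $L$. The formal series $\beta=\sum_{i\geq0}\beta_i$ satisfies the Jacobi identity. Here and below, an identity between formal series of germs is understood degree by degree. In each degree it has finitely many terms, and it holds beyond a bound which depends on that degree.

Let $\hat Y$ be the ring of formal series $\sum_{i\geq i_0}\lambda_i$, where $\lambda_i$ is a linear germ of degree $i$. It contains $E$, and $\ad$ embeds $\LL$ in it. Let $f$ be an isomorphism between two open subgroups of $\Gamma$. By Corollary \ref{shift}, there is a $C$ such that $f$ induces linear maps $\Gamma_n/\Gamma_{n+c+C}\to\Gamma_{n-C}/\Gamma_{n+c}$ for every $c$ and all large $n$. Their components define an element $f_*\in\hat Y$. It depends only on $f$ near $1$, and
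\[(ff')_*=f_*f'_*,\qquad f_*\beta(x,y)=\beta(f_*x,f_*y).\]

\begin{lemme}
There is a $\lambda=1+\lambda_1+\lambda_2+\cdots$ in $\hat Y$ such that $\lambda\beta(\lambda^{-1}x,\lambda^{-1}y)=[x,y]$.
\end{lemme}

If $\beta_i=0$ for $0<i<j$, the Jacobi identity says that $\beta_j$ is a cocycle. By Proposition \ref{rig}, $\beta_j=d\eta$ with $\eta$ of degree $j$. Transforming $\beta$ by $1+\eta$ removes $\beta_j$. The product of these transformations converges in $\hat Y$. $\Box$

\begin{lemme}\label{norm}
For $f$ as above, conjugation by $\theta=\lambda f_*\lambda^{-1}$ in $\hat Y$ preserves $E$ and $\ad\LL$.
\end{lemme}

We have the formal identity $\theta[x,y]=[\theta x,\theta y]$. For $z\in E$, the element $z'=\theta z\theta^{-1}$ therefore satisfies $z'[x,y]=[x,z'y]$. By Lemma \ref{germ}, its homogeneous components lie in $R$, so $z'\in E$. The same applies to $\theta^{-1}$. Thus $\theta$ induces an automorphism $\sigma$ of $E$.

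Fix $c$. Finitely many components of the same identity show that, for all large $n$ and $x\in L_n$,
\[\theta\ad(x)\theta^{-1}\in\ad\LL+(\text{terms of degree}\geq n+c).\]
The formula $\theta\ad(x)\theta^{-1}=\sigma(u)^{-j}\,\theta\ad(u^jx)\theta^{-1}$ extends this to every $n\in\mathbb Z$. Since $c$ is arbitrary, $\theta\ad(x)\theta^{-1}\in\ad\LL$ for homogeneous $x$. By continuity this holds for all $x\in\LL$. $\Box$

We obtain an element $\rho(f)\in\Aut(\LL)$, which is multiplicative in $f$. For $\gamma\in\Gamma$, define $\rho(\gamma)$ by taking for $f$ the conjugation by $\gamma$. If $\gamma\in\Gamma_n$, then $f_*=1+\ad\bar\gamma$ up to terms of degree $>n$. The same is then true of $\theta$ and of $\rho(\gamma)$. This shows that $\rho$ is continuous. Since $L$ has trivial centre, it also shows that $\rho$ is injective, and Proposition \ref{lin} is proved. $\Box$

\section{Proof of Theorem \ref{main}}

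Call a closed subgroup $\Gamma\subset A_{n_0}$ {\em adapted} if, for every $n\geq n_0$, the terms of degree $n$ of the elements of $\Gamma_n=\Gamma\cap A_n$ are exactly the elements of $\ad L_n$. Adapted groups are of type $L$. By Proposition \ref{lin}, every non-analytic group of type $L$ is isomorphic to an adapted group.

\begin{lemme}\label{appr}
Let $\Gamma$ be adapted and let $c\geq1$. For large $n$, every $\gamma\in\Gamma_n$ is equal to $1+\ad w$ up to terms of degree $\geq n+c$, for some $w\in\LL$.
\end{lemme}

Since $\ad L_n$ commutes with $E$, we have $\varphi(\Gamma_n)\subset\N_{n+1}$. Suppose that $\varphi(\Gamma_n)\subset\N_{n+j}$ for all $n\geq N$. By Lemma \ref{id}, for large $n$ the group $\Gamma_n$ is generated by the $[\Gamma_a,\Gamma_b]$ with $a,b\geq N$ and $a+b\geq n$. Hence $\varphi(\Gamma_n)\subset\N_{n+2j}$ for large $n$. By iteration, $\varphi(\Gamma_n)\subset\N_{n+c}$ for large $n$.

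For such an $n\geq c$ and $\gamma\in\Gamma_n$, the homogeneous components of $\gamma-1$ of degree $<n+c$ are derivations of $L$ commuting with $u$. They are inner by (\ref{wh}). $\Box$

\begin{propo}\label{nl}
Let $\Gamma$ be adapted, and assume that $\varphi$ is injective on $\Gamma$. Then every abelian subgroup $H$ satisfies $\log|H:H\cap\Gamma_n|=o(n)$, and no open subgroup of $\Gamma$ is linear over a local field.
\end{propo}

We may assume that $H$ is infinite. The field fixed by $\varphi(H)$ is then $k$, because $E$ is finite over every closed subfield strictly containing $k$. Set $D=\dim\g$ and fix $W$. For the first assertion, it is enough to show that for large $n$ the interval $[n,n+W]$ contains at most $D$ depths of elements of $H$.

Suppose that for infinitely many $n$ there are $\gamma_0,\dots,\gamma_D\in H$ with distinct depths in this interval. By Lemma \ref{appr}, $\gamma_i=1+\ad w_i$ up to terms of degree $\geq n+c_n$, where $c_n\to\infty$ and $v(w_i)$ is the depth of $\gamma_i$. As $H$ is abelian, $v(\gamma w_i-w_i)\geq n+c_n$ for all $\gamma\in H$.

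Set $j=\lfloor n/m\rfloor$. Along a subsequence, the vectors $u^{-j}w_i$ converge to nonzero vectors $z_i$ with distinct valuations. For $\gamma\in H$, let $a_\gamma$ be a limit point of the units $(u/\varphi(\gamma)u)^j$ along this subsequence. Then $\gamma z_i=a_\gamma z_i$ for all $i$. Since $\dim_E\LL=D$, the $z_i$ are linearly dependent. Take a relation of minimal length with one coefficient equal to $1$. By minimality its coefficients are fixed by $\varphi(H)$, so they lie in $k$. This is impossible for vectors with distinct valuations.

For the second assertion we use a theorem of Pink \cite[Corollary 0.5]{pi}. It says that a compact linear group over a local field has closed normal subgroups $U_3\subset U_2\subset U_1$ such that $U_1$ is open, $U_1/U_2$ is abelian, $U_3$ is soluble, and $U_2/U_3$ is the image in the adjoint group of a compact open subgroup of a simply connected semisimple group over a local field.

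Suppose an open subgroup of $\Gamma$ is linear. By Proposition \ref{sand}, $U_3=1$ and $U_2$ is open. So $\Gamma$ has an open subgroup $\Delta$ isomorphic to a congruence subgroup of a semisimple group. The congruence subgroups $\Delta_i$ are normal in $\Delta$ and satisfy $\log|\Delta:\Delta_i|=O(i)$. By Proposition \ref{sand}, $\Delta_i\supset\Gamma_{n_i}$ with $n_i=O(i)$. The intersection $H$ of $\Delta$ with a maximal torus satisfies $|H:H\cap\Delta_i|\geq p^{i-O(1)}$. This contradicts the first assertion. $\Box$

Now let $\Gamma$ be any group of type $L$. Suppose first that it is $p$-adic analytic. A nonzero ideal of its Lie algebra corresponds to an infinite subgroup with open normalizer, which is open by Proposition \ref{sand}. As $\Gamma$ has no open abelian subgroup, its Lie algebra is simple. It is therefore the Lie algebra of an absolutely simple group over a finite extension of $\mathbb Q_p$, and we are in case (i).

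Otherwise, consider the kernel of $\varphi\rho$. It is either open or trivial. If it is open, then $\rho(\Gamma_n)\subset P_n$ for large $n$, and equality holds because both groups have graded Lie algebra $L_{\geq n}$. If it is trivial, Proposition \ref{nl} gives (iii). This proves Theorem \ref{main}. $\Box$

\section{Proof of Theorem \ref{ex}}

We need to perturb finite subgroups of $\N$. The next lemma combines Camina's use of embedding problems \cite{ca} with the norm congruence underlying fields of norms \cite{wi}, following Fesenko \cite[\S5]{fe}.

\begin{lemme}\label{as}
Let $Q$ be a finite subgroup of $\N$, let $\pi:Q'\to Q$ be a surjection of finite $p$-groups, and let $M\geq1$. There is an injective homomorphism $\iota:Q'\to\N$ which is congruent to $\pi$ modulo $\N_M$.
\end{lemme}

By induction we may assume that $Z=\ker\pi$ is central of order $p$. Identify $Z$ with $\Fp\subset E$. By the normal basis theorem, $H^1(Q,E)=H^2(Q,E)=0$. So the inclusion $Z\to E$ extends to a $1$-cocycle $\gamma\mapsto b_\gamma$ of $Q'$. The cocycle $b_\gamma^p-b_\gamma$ factors through $Q$, so it equals $\gamma(f)-f$ for some $f\in E$. Then $Q'$ acts faithfully on $E'=E[y]/(y^p-y-f)$ by $\gamma(y)=y+b_\gamma$.

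We may add to $f$ any element of the fixed field $E^Q$. Write $\wp(z)=z^p-z$. The group $E^Q/\wp E^Q$ is infinite, and its map to $E/\wp E$ has finite kernel. Only finitely many classes of $E/\wp E$ have a representative with a pole of bounded order. We can therefore make $E'/E$ a totally ramified field extension whose ramification break $s$ is as large as we like.

Let $\mathcal O,\mathcal O'$ be the rings of integers, with maximal ideals $\mathfrak p,\mathfrak p'$. The group $Z$ acts trivially on $\mathcal O'/\mathfrak p'^{s+1}$, so $N_{E'/E}(z)\equiv z^p\bmod\mathfrak p'^{s+1}$ for $z\in\mathcal O'$. If $pj\leq s+1$, the norm thus induces a $Q'$-equivariant ring isomorphism $\mathcal O'/\mathfrak p'^j\to\mathcal O/\mathfrak p^j$. Lift it to a field isomorphism $E'\to E$ which is the Frobenius map on $k$ and sends some uniformizer to its norm. Transporting the action of $Q'$ to $E$ gives the required $\iota$, provided $m(j-1)\geq M$. $\Box$

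Since $p\nmid m$, each $\sigma\in\N$ extends to $k((\tau))$ by $\tau\mapsto\tau(\sigma(u)/u)^{1/m}$, and so acts on $\LL$. This embeds $\N_n$ in $A_n$, and $\Pi=P\rtimes\N$ in $A_1$. Increasing $c$ if necessary, we assume $c\geq C$, where $C$ is the constant of Lemma \ref{id} for $N=1$.

The closed subgroups of $\Pi$ form a compact metrizable space, the inverse limit of the sets of subgroups of the finite groups $\Pi/P_M\N_M$. Let $\mathcal X$ be the closed subspace consisting of the $\Gamma$ such that
\[\Gamma\N=\Pi,\qquad\Gamma\cap P_n\N\subset P_n\N_{n+c}\quad\text{for all }n\geq1.\]

\begin{lemme}\label{same}
Every $\Gamma\in\mathcal X$ is adapted, with $n_0=1$. The map $\Gamma\to P$ given by $g\sigma\mapsto g$, for $g\in P$ and $\sigma\in\N$, is a homeomorphism with the two properties listed in Theorem \ref{ex}.
\end{lemme}

The map is bijective because $\Gamma\N=\Pi$ and $\Gamma\cap\N=1$. If $\gamma=g\sigma\in\Gamma$ and $g\in P_n$, then $\gamma\equiv g$ modulo $A_{n+c}$. So $\Gamma$ is adapted, and the map identifies both $\Gamma_n/\Gamma_{n+c}$ and $P_n/P_{n+c}$ with the same subgroup of $A_n/A_{n+c}$. For any $\gamma=g\sigma\in\Gamma$ we have $\sigma\in A_{c+1}$, so $\gamma$ and $g$ act on this subgroup in the same way.

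Let $H$ be a nontrivial normal subgroup of $\Gamma$ or of $P$, and let $n$ be the least depth of its elements. By Proposition \ref{sand}, $H$ and its commutator group with the whole group both lie between the levels $n$ and $n+c$. The second property follows. $\Box$

Let $\mathcal X_f$ be the set of $\Gamma\in\mathcal X$ containing some $P_N$. It contains $P$. Let $\mathcal Y$ be its closure, and let $\mathcal Y_0$ be the set of $\Gamma\in\mathcal Y$ with $\Gamma\cap P=1$.

\begin{lemme}
The set $\mathcal Y_0$ is a dense $G_\delta$ in $\mathcal Y$.
\end{lemme}

The condition $\Gamma\cap P\subset P_N$ is open, since it says that $\Gamma$ avoids a compact set. By Baire's theorem, it is enough to approximate each $\Gamma\in\mathcal X_f$, for every large $N$, by groups $\Gamma'\in\mathcal X_f$ with $\Gamma'\cap P=P_N$.

Take $N$ with $P_N\subset\Gamma$, and any $M\geq N+c$. Apply Lemma \ref{as} to $\Gamma/P_N\to\varphi(\Gamma)$, and set
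\[\Gamma'=\{g\,\iota(\gamma P_N)\ :\ \gamma=g\sigma\in\Gamma\}.\]
The automorphisms $\sigma$ and $\iota(\gamma P_N)$ act in the same way on $P/P_N$. So $\gamma P_N\mapsto(gP_N,\iota(\gamma P_N))$ is a homomorphism to $(P/P_N)\rtimes\N$. The set $\Gamma'$ is the inverse image in $\Pi$ of its image, hence a subgroup, and $\Gamma'\N=\Pi$.

If $g\in P_n$ with $n\leq N$, then $\iota(\gamma P_N)\in\N_{n+c}\N_M=\N_{n+c}$. If $g\in P_N$, then $\gamma=g$ and $\iota(\gamma P_N)=1$. Thus $\Gamma'\in\mathcal X_f$. Since $\iota$ is injective, $\Gamma'\cap P=P_N$. Finally, $\Gamma$ and $\Gamma'$ have the same image in $\Pi/P_M\N_M$, and $M$ is arbitrarily large. $\Box$

By Proposition \ref{nl}, no open subgroup of a member of $\mathcal Y_0$ is linear over a local field. The members of $\mathcal Y_0$ are therefore of the third kind, and none is commensurable with a member of $\mathcal X_f$.

It remains to count commensurability classes. For $j\geq1$, let $\mathcal R_j$ be the set of pairs $(\Gamma,\Gamma')\in\mathcal Y^2$ for which there is a subgroup $\Delta\subset\Gamma\times\Gamma'$ such that:
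\begin{itemize}
\item the projections of $\Delta$ contain $\Gamma_j$ and $\Gamma'_j$;
\item for every $(\gamma,\gamma')\in\Delta$, the depth of each coordinate is at most $j$ plus the depth of the other.
\end{itemize}
These conditions pass to limits in the compact space of subgroups of $\Pi\times\Pi$, so $\mathcal R_j$ is closed. Such a $\Delta$ is the graph of an isomorphism between open subgroups. Conversely, by Corollary \ref{shift}, every commensurable pair lies in some $\mathcal R_j$.

Each $\mathcal R_j$ misses the dense set $\mathcal X_f\times\mathcal Y_0$, so it is nowhere dense. Commensurability is thus a meagre relation on the nonempty Polish space $\mathcal Y_0$, which in particular has no isolated point. By Mycielski's theorem \cite[19.1]{ke}, a meagre relation on such a space admits a Cantor set of pairwise unrelated points. Together with Lemma \ref{same} and Proposition \ref{sand}, this proves Theorem \ref{ex}. $\Box$

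\section{The general case}

We now allow the ambient group to be any locally compact group $\mathcal G$ containing a group $\Gamma$ of type $L$ as an open subgroup. The models are a whole parahoric subgroup and the group $G(F)$. A small amount of extra symmetry is enough to exclude the groups of the previous section.

\begin{theo}\label{gen}
If $\Gamma$ is of the third kind, then $\varphi\rho$ extends to a continuous homomorphism $\mathcal G\to\Aut(E)$ with discrete kernel. Consequently $\Gamma$ is of the first or second kind, and $\mathcal G$ is locally isomorphic to a simple algebraic group over a local field, in each of the following cases:
\begin{itemize}
\item $\mathcal G$ has no proper open subgroup of finite index, for instance if it is topologically simple;
\item $\mathcal G$ is profinite, and some $g\in\mathcal G$ normalizes every $\Gamma_n$ and acts on $\gr\Gamma$ by a nontrivial $R$-linear automorphism of $L$ of order prime to $p$.
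\end{itemize}
\end{theo}

Assume that $\Gamma$ is of the third kind. Conjugation by an element of $\mathcal G$ restricts to an isomorphism between open subgroups of $\Gamma$. So Lemma \ref{norm} extends $\rho$ to $\mathcal G$. The homomorphism $\varphi\rho$ is continuous and injective on the open subgroup $\Gamma$, which gives the first assertion.

Since $\Aut(E)$ is profinite and $\varphi\rho$ is nontrivial, $\mathcal G$ has a proper open subgroup of finite index. This excludes the first case.

In the second case, replace $g$ by its prime-to-$p$ part in $\overline{\langle g\rangle}$, which acts on $\gr\Gamma$ in the same way. This action is $R$-linear, so $\varphi\rho(g)$ lies in the pro-$p$ group $\N$ and is trivial. For large $n$ and $\gamma\in\Gamma_n$, the commutator $[g,\gamma]$ then lies in $\Gamma\cap\ker\varphi\rho=1$. So $g$ acts trivially on $L_{\geq n}$, and by $R$-linearity on $L$. This is a contradiction.

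Finally, $P_n$ is open in the group of $E$-linear automorphisms of $\LL$, whose identity component is an absolutely simple adjoint group. This gives the statement about local isomorphism for the second kind, and Theorem \ref{main} gives it for the first. $\Box$

Caprace and Stulemeijer \cite{cs} recognize simple algebraic groups among compactly generated simple locally compact groups from the existence of an open subgroup which is linear over a local field. Under (H), Theorem \ref{gen} derives that hypothesis from the graded Lie algebra alone.

\end{document}
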